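\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\KK}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\GA}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\GM}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\LND}{\operatorname{LND}}
\newcommand{\Frac}{\operatorname{Frac}}
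\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wR}{\widetilde{R}}

\begin{document}

\title[Reconstruction of affine varieties from their automorphism group]{On the reconstruction of affine varieties\\ from their automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Key words}: automorphism groups, affine varieties, locally nilpotent derivations, cylinders.}

\begin{abstract}
Let $X$ be an affine variety over an uncountable algebraically closed field of characteristic zero. We prove that the abstract group $\Aut(X)$ determines the function field of $X$ as soon as $\GA^2$ acts on $X$ with a two-dimensional orbit. If $X$ is a product of two varieties with non-trivial $\GA$-actions, it determines the normalization of $X$. It determines $X$ itself, among all affine varieties, if $X=Z\times\AF^2$ with $Z$ arbitrary, or if $X=Z\times\AF^1$ with $Z$ normal and admitting a non-trivial $\GA$-action. All these statements hold up to an automorphism of the base field. As a tool, we prove a rigidity property of subrings of a polynomial ring under differential operators of infinite order with constant coefficients.
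\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $\KK$ is an uncountable algebraically closed field of characteristic zero, $\GA$ and $\GM$ are its additive and multiplicative groups, and varieties are irreducible but not necessarily normal. An affine variety is called rigid if it carries no non-trivial $\GA$-action. The automorphism group of a non-rigid affine variety $X$ of dimension at least two is infinite dimensional, and a basic problem is to decide how much of $X$ can be recovered from the abstract group $\Aut(X)$. Twisting $X$ by an automorphism of $\KK$ does not change this group, so one can only hope to recover $X$ up to such a twist.

The case of the affine space was settled by Cantat, Regeta and Xie \cite{CRX}, after Kraft \cite{Kr} had treated isomorphisms of ind-groups. Liendo, Regeta and Urech \cite{LRU} characterized normal toric surfaces among normal affine surfaces. Regeta and van Santen \cite{RvS} proved that, with the exception of tori, normal affine toric varieties are determined among normal affine varieties, and smooth affine spherical varieties among smooth ones. D\'iaz and Liendo \cite{DL} showed that normality matters: every singular normal affine toric surface shares its automorphism group with a non-normal one. Together with Regeta \cite{DLR}, they then proved that a normal affine toric variety other than a torus is determined among all affine varieties exactly when it is the product of $\AF^1$ and a toric variety. In the opposite direction, generic Danielewski surfaces have isomorphic abstract automorphism groups \cite{LR}.

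In all of these positive results a connected solvable group acts on $X$ with a dense orbit. The variety is thus rational, and it is recovered from weights. For groups of birational transformations no such restriction is needed: they detect rationality \cite{RUvS} and the birational type of a ruled complex variety \cite{CERUvS}. To our knowledge, no comparable statement was available for automorphism groups of affine varieties.

The purpose of this paper is to provide one. Let $X$ and $Y$ be affine varieties with $\Aut(X)\simeq\Aut(Y)$. We prove in Theorem~\ref{thm:birational} that if $\GA^2$ acts on $X$ with a two-dimensional orbit, then $X$ and $Y$ are birational up to a field automorphism. In particular, the group detects the dimension and the rationality of every such variety. Our main result, Theorem~\ref{thm:main}, is biregular. If $X$ is a product of two non-rigid varieties, then $X$ and $Y$ have isomorphic normalizations, up to a field automorphism. If $X=Z\times\AF^1$ with $Z$ normal and non-rigid, or if $X=Z\times\AF^2$ with $Z$ any affine variety, then $X$ and $Y$ are themselves isomorphic up to a field automorphism. Thus \emph{every affine variety becomes determined by its automorphism group after multiplication by the affine plane}. The affine spaces of dimension at least two, and the toric cylinders of \cite{DLR} other than $\GM^n\times\AF^1$, are special cases.

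These statements are sharp in several respects. Two independent $\GA$-actions that do not commute are not enough to recover even the dimension (Example~\ref{ex:free}). The birational conclusion of Theorem~\ref{thm:birational} cannot be made biregular, even for smooth threefolds (Example~\ref{ex:threefolds}). Finally, $\AF^2$ cannot be replaced by $\AF^1$ when $Z$ is arbitrary (Remark~\ref{rem:sharp}).

Our starting point is the theorem of Regeta and van Santen, which rests on \cite{CRX}, that group isomorphisms preserve unipotent elements. This is the only point in the proofs of our theorems where $\KK$ has to be uncountable. We then recover a field from commutators, following an idea that goes back to Mal'cev \cite{Ma}. Commutators determine a ring of $\GA$-invariants only up to a differential operator of infinite order, which need not respect products. We remove this ambiguity by a spectral argument over a non-archimedean field.

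Section~\ref{sec:prelim} contains the background material. In Section~\ref{sec:field} we reconstruct the function field. Section~\ref{sec:operators} deals with differential operators and rings of invariants. The main result is proved in Section~\ref{sec:products}.

\section{Preliminaries}\label{sec:prelim}

We gather here the facts on derivations, normalization and valued fields that will be used later.

\subsection{Field automorphisms}

Two affine varieties $X$ and $Y$ are isomorphic \emph{up to a field automorphism} if there is a ring isomorphism $\KK[X]\to\KK[Y]$ mapping $\KK$ onto $\KK$. Birational equivalence up to a field automorphism is defined likewise with function fields. The condition on $\KK$ is in fact automatic, since $\KK$ is the set of elements of $\KK(X)$ having roots of all orders. If $X$ is defined over $\QQ$, these notions reduce to the usual ones.

\subsection{Locally nilpotent derivations}

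We refer to \cite[Chapter~1]{Fr} for this subsection. Let $R=\KK[X]$. We identify $\Aut(X)$ with the group of $\KK$-automorphisms of $R$ and we write $\LND(R)$ for the set of locally nilpotent derivations. The map $\delta\mapsto\exp\delta$ is a bijection from $\LND(R)$ onto the set of unipotent elements of $\Aut(X)$, that is, the elements in the image of some $\GA$-action. Two locally nilpotent derivations commute if and only if their exponentials do. We put $\Ad(g)\delta=g\delta g^{-1}$.

Let $\delta\in\LND(R)$ be non-zero. Its kernel $R^\delta$ is factorially closed. A local slice is an element $s\in R$ such that $c=\delta(s)$ is a non-zero element of $R^\delta$. Local slices exist, and the slice theorem states that $R_c$ is the polynomial ring $(R^\delta)_c[s]$. We define
$$A(\delta)=\{f\delta\mid f\in\Frac(R^\delta)\text{ and } f\delta(R)\subset R\}\,.$$
By the slice theorem, $A(\delta)$ is the set of locally nilpotent derivations that vanish on $R^\delta$, and also the set of those that are proportional to $\delta$ over $\KK(X)$. Its elements commute with each other. The next lemma is well known.

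\begin{lemma}\label{lem:coordinates}
Let $\delta_1,\dots,\delta_r\in\LND(R)$ be pairwise commuting and linearly independent over $\KK(X)$, and let $C$ be the intersection of their kernels. Then for some non-zero $c\in C$ the ring $R_c$ is a polynomial ring $C_c[x_1,\dots,x_r]$ with $\delta_i=\partial/\partial x_i$.
\end{lemma}

\begin{proof}
Let $C_i$ be the intersection of the kernels of the $\delta_j$ with $j\neq i$. By induction on $r$, a derivation vanishing on $C_i$ is a $\KK(X)$-linear combination of these $\delta_j$. Hence $\delta_i$ restricts to a non-zero derivation of $C_i$ and has a local slice $s_i\in C_i$. Put $x_i=s_i/\delta_i(s_i)$ and $c=\prod_i\delta_i(s_i)$, and apply the slice theorem $r$ times.
\end{proof}

\begin{definition}
A \emph{commuting pair} on $X$ is a pair $(\delta_1,\delta_2)$ of commuting locally nilpotent derivations of $R$ that are linearly independent over $\KK(X)$.
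\end{definition}

A commuting pair is the same thing as a $\GA^2$-action with a two-dimensional orbit. It exists if and only if some principal open subset of $X$ has the form $Z\times\AF^2$. One direction is Lemma~\ref{lem:coordinates}. For the other, if $R_c=\KK[Z][x,y]$, then $(c^n\partial_x,c^n\partial_y)$ is a commuting pair for large $n$. A commuting pair also exists whenever $\Aut(X)$ contains a non-commutative unipotent algebraic group: in its Lie algebra, take a central $\delta_1\neq0$ and any $\delta_2\notin A(\delta_1)$.

\subsection{Normalization and rings of invariants}\label{sec:notation}

We denote by $\wR$ the normalization of $R$. Since $\GA$-actions lift to the normalization, every element of $\LND(R)$ extends to an element of $\LND(\wR)$.

Fix a commuting pair $(\delta_1,\delta_2)$ and let $C=R^{\delta_1}\cap R^{\delta_2}$ and $L=\Frac C$. By Lemma~\ref{lem:coordinates} we have $LR=L[x,y]$ with $\delta_1=\partial_x$ and $\delta_2=\partial_y$. The coordinates $x$ and $y$ are unique up to adding elements of $L$. As $L[x,y]$ is normal, it contains $\wR$. We define $B$, $P$ and $Q$ by
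$$B=\wR^{\delta_2}=\wR\cap L(x)\subset L[x],\qquad A(\delta_2)=P\delta_2,\qquad A(\delta_1)=Q\delta_1\,.$$
The ring $B$ is stable under $\partial_x$ and spans $L[x]$ over $L$. Both $P$ and $Q$ are $C$-modules containing $C$.

\begin{lemma}\label{lem:B}
With this notation the following hold.
\begin{enumerate}[$(i)$]
\item There is a non-zero $c\in C$ with $cB\subset P$ and $cP\subset B$. In particular, $LP=L[x]$.
\item $B$ is a Krull domain, and $B=\{f\in L[x]\mid w(f)\geq0\text{ for all }w\in W\}$ for a set $W$ of discrete valuations of $L(x)$ with the following properties: each $w\in W$ is trivial on $\KK$ and non-trivial on $L$, and the residue of some element of $B$ is transcendental over the residue field of $w|_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\wR$ is a finite $R$-module contained in $LR$, we can choose $c$ with $c\wR\subset R$ and $cy\in R$. Then $cB\subset R^{\delta_2}\subset P$, and for $f\in P$ we have $cf=f\delta_2(cy)\in R\cap L(x)\subset B$. This gives $(i)$.

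The ring $B=\wR\cap L(x)$ is a Krull domain, defined by the restrictions of the valuations of the prime divisors of $\spec\wR$. The valuations given by the height one primes of $B$ are among these restrictions, and they suffice to define $B$ \cite[Theorem~12.3]{Mat}. Those that are trivial on $L$ are non-negative on $LB=L[x]$. Let $W$ consist of the others, and let $w\in W$ and $n=\dim X$. As $w$ is the restriction of a divisorial valuation of $L(x,y)$, its residue field has transcendence degree at least $n-2$ over $\KK$. The residue field of the non-trivial valuation $w|_L$ has transcendence degree at most $n-3$. Finally, the residue field of $w$ is generated by residues of elements of $B$, because its valuation ring is a localization of $B$.
\end{proof}

\subsection{Non-archimedean discs}\label{sec:discs}

Let $K$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value that is trivial on $\QQ$. Let $K^\circ$ be its valuation ring. For a closed disc $D$ of center $a\in K$ and radius $r\in|K^*|$, we let $\OO(D)$ be the completion of $K[x]$ for the Gauss norm $|\sum c_n(x-a)^n|_D=\max|c_n|r^n$.

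Let $b\in K[x]$ be non-constant. Over $K$, and over any valued extension of $K$, the set $\{|b|\leq1\}$ is the disjoint union of finitely many such discs $D_0,\dots,D_q$, and $|b|_{D_i}=1$. It is a Weierstrass domain with affinoid algebra $\prod_i\OO(D_i)$, see \cite[Sections~7.2, 8.2 and~9.7]{BGR}. Hence $K[x]$ is dense in $\prod_i\OO(D_i)$, and a homomorphism from $K[x]$ to a commutative Banach $K$-algebra that sends $b$ to an element of norm at most $1$ extends continuously to $\prod_i\OO(D_i)$.

\section{Isomorphisms of automorphism groups and function fields}\label{sec:field}

From now on $X$ and $Y$ are affine varieties, $R=\KK[X]$, $R'=\KK[Y]$, and $\theta\colon\Aut(X)\to\Aut(Y)$ is an isomorphism of abstract groups. We rely on the following result.

\begin{theorem}[{\cite[Corollary~B]{RvS}}]
The isomorphism $\theta$ maps unipotent elements to unipotent elements.
\end{theorem}

Applying it to $\theta$ and $\theta^{-1}$, we get a bijection $\LND(R)\to\LND(R')$, $\delta\mapsto\delta'$, defined by $\theta(\exp\delta)=\exp\delta'$. This bijection intertwines $\Ad(g)$ with $\Ad(\theta(g))$. Two derivations $\delta,\varepsilon\in\LND(R)$ commute if and only if $\delta',\varepsilon'$ do, and in that case $(\delta+\varepsilon)'=\delta'+\varepsilon'$. In particular, the bijection is $\QQ$-linear on each $A(\delta)$.

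The maximal commutative unipotent subgroups of $\Aut(X)$ are described in \cite[Theorem~A]{RvS}. Our first task is to single out the groups $\exp A(\delta)$ among them.

\begin{lemma}\label{lem:quadratic}
Let $\delta,\varepsilon\in\LND(R)$ with $\delta\neq0$, and let $N=\Ad(\exp\varepsilon)-\id$. If $N$ preserves $A(\delta)$ and $N^2=0$ on $A(\delta)$, then $\varepsilon\in A(\delta)$. In particular, $N=0$ on $A(\delta)$.
\end{lemma}

\begin{proof}
For $\eta\in A(\delta)$ and $n\in\ZZ$ we have $\exp(n\varepsilon)\,\eta\,\exp(-n\varepsilon)=\eta+nN(\eta)$. Evaluated at an element of $R$, both sides are polynomials in $n$, and the coefficients of $n^2$ give $[\varepsilon,[\varepsilon,\eta]]=0$. Taking $\eta=\delta$ and $\eta=f\delta$ we obtain
$$\varepsilon^2(f)\,\delta+2\varepsilon(f)\,[\varepsilon,\delta]=0\quad\text{for all } f\in R^\delta\,.$$
Subtracting $2f$ times this identity from the identity for $f^2$ leaves $2\varepsilon(f)^2\delta=0$. Thus $\varepsilon$ vanishes on $R^\delta$.
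\end{proof}

\begin{proposition}\label{prop:replicas}
For every non-zero $\delta\in\LND(R)$, the image of $A(\delta)$ in $\LND(R')$ is $A(\delta')$.
\end{proposition}

\begin{proof}
Let $A'$ be this image. Its elements commute, and by Lemma~\ref{lem:quadratic} it contains every locally nilpotent derivation that commutes with all of them. Choose a maximal family $\eta_1=\delta',\eta_2,\dots,\eta_r$ in $A'$ that is linearly independent over $\KK(Y)$. Let $C'$ be the intersection of their kernels and let $x_1,\dots,x_r$ be coordinates as in Lemma~\ref{lem:coordinates}. An element of $A'$ has the form $\sum f_i\eta_i$, and $f_i\in\Frac C'$ since it commutes with each $\eta_j$. Conversely, a derivation of $R'$ of this form is locally nilpotent and commutes with $A'$, so it lies in $A'$.

Suppose that $r\geq2$. Choose a non-zero $c\in C'$ with $cx_1\in R'$ and let $\varepsilon\in\LND(R)$ be such that $\varepsilon'=cx_1\eta_2$. The operator $\Ad(\exp\varepsilon')-\id$ sends $\sum f_i\eta_i$ to $-cf_1\eta_2$. It is therefore a non-zero endomorphism of $A'$ with square zero, which contradicts Lemma~\ref{lem:quadratic} for $\varepsilon$. Hence $r=1$ and $A'=A(\delta')$.
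\end{proof}

Let now $(\delta_1,\delta_2)$ be a commuting pair on $X$. By Proposition~\ref{prop:replicas} we have $\delta_2'\notin A(\delta_1')$, so $(\delta_1',\delta_2')$ is a commuting pair on $Y$. We use the notation of Section~\ref{sec:notation}, with primes for the objects attached to $Y$. A power series $\mu\in L[[t]]$ defines an operator $\mu(\partial_x)$ on $L[x]$, since $\partial_x$ is locally nilpotent.

\begin{proposition}\label{prop:field}
There is a field isomorphism $\varphi\colon\KK(X)\to\KK(Y)$ with $\varphi\delta_i=\delta_i'\varphi$ for $i=1,2$ such that, after identifying the two fields by $\varphi$,
\begin{equation}\label{eq:PP}
P'\cap L=P\cap L\qquad\text{and}\qquad P'+L=\mu(\partial_x)P+L
\end{equation}
for some $\mu\in1+t^2L[[t]]$. For the same $\varphi$, the analogous equalities hold for $Q$, $Q'$ and $\partial_y$, with a possibly different series.
\end{proposition}

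\begin{proof}
By Proposition~\ref{prop:replicas}, the formulas $(f\delta_2)'=\alpha(f)\delta_2'$ and $(f\delta_1)'=\beta(f)\delta_1'$ define $\QQ$-linear bijections $\alpha\colon P\to P'$ and $\beta\colon Q\to Q'$ with $\alpha(1)=\beta(1)=1$. An element $f\in P$ lies in $L$ if and only if $f\delta_2$ commutes with $\delta_1$. Hence $\alpha(P\cap L)=P'\cap L'$, and similarly $\beta(Q\cap L)=Q'\cap L'$.

Write $\partial$ for both $\partial_x$ and $\partial_{x'}$. For $a\in Q\cap L$, the operator $\Ad(\exp a\delta_1)$ sends $f(x)\delta_2$ to $f(x+a)\delta_2$. So $\alpha$ intertwines translation by $a$ with translation by $\beta(a)$. The logarithms of these locally unipotent operators are $a\partial$ and $\beta(a)\partial$. Therefore $a\,\partial P\subset P$ and $\alpha(a\,\partial f)=\beta(a)\,\partial\alpha(f)$ for all $f\in P$. The case $a=1$ shows that $\alpha$ commutes with $\partial$, and then
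\begin{equation}\label{eq:product}
\alpha(ag)=\beta(a)\alpha(g)\quad\text{for all } a\in Q\cap L\text{ and } g\in\partial P\,.
\end{equation}

The set $\partial P$ is a $C$-submodule of $P$ that spans $L[x]$ over $L$. Applying \eqref{eq:product} to $(ac)g=a(cg)$ with $g\neq0$ gives $\beta(ac)=\beta(a)\beta(c)$ for $a\in Q\cap L$ and $c\in C$. Hence $\beta|_C$ extends to a field embedding $\sigma\colon L\to L'$, and $\beta=\sigma$ on $Q\cap L$. The image of $\sigma$ contains $Q'\cap L'\supset C'$, so $\sigma$ is an isomorphism. By symmetry, $\alpha$ agrees on $P\cap L$ with a field isomorphism $\tau\colon L\to L'$. Taking $a\in C$ and a non-zero $g\in\partial P\cap L$ in \eqref{eq:product}, we find $\tau=\sigma$.

By \eqref{eq:product}, the bijection $\alpha\colon\partial P\to\partial P'$ extends to a $\sigma$-semilinear bijection $\widehat\alpha\colon L[x]\to L'[x']$. It commutes with $\partial$, and $\widehat\alpha(1)=1$ because $\tau=\sigma$. Thus $\widehat\alpha(x)\in x'+L'$, and we may choose the coordinate $x'$ to be $\widehat\alpha(x)$. We choose $y'$ in the same way using $\beta$. Let $\varphi\colon L(x,y)\to L'(x',y')$ be the extension of $\sigma$ with $\varphi(x)=x'$ and $\varphi(y)=y'$, and identify the two fields. The first equality in \eqref{eq:PP} holds since $\alpha=\sigma$ on $P\cap L$.

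Now $\widehat\alpha$ is an $L$-linear operator on $L[x]$ commuting with $\partial$. It is therefore equal to $\mu(\partial)$, where $\mu=\sum_n\widehat\alpha(x^n)(0)\,t^n/n!$. As it fixes $1$ and $x$, we have $\mu\in1+t^2L[[t]]$. Finally, for $f\in P$ we have $\partial\widehat\alpha(f)=\alpha(\partial f)=\partial\alpha(f)$, so $\alpha(f)-\mu(\partial)f\in L$. This proves the second equality. The statement for $Q$ follows by symmetry.
\end{proof}

The existence of $\varphi$ is the main result of this section.

\begin{theorem}\label{thm:birational}
Let $X$ be an affine variety on which $\GA^2$ acts with a two-dimensional orbit, and let $Y$ be an affine variety with $\Aut(Y)\simeq\Aut(X)$. Then $X$ and $Y$ are birational up to a field automorphism. In particular, $\dim X=\dim Y$, and $X$ is rational, stably rational or unirational if and only if $Y$ is.\qed
\end{theorem}

The next two examples show that the commutativity in the hypothesis cannot be dropped and that the conclusion cannot be made biregular. For $d\geq0$, take $d$ smooth projective curves without automorphisms and of pairwise distinct genera, remove one point from each, and let $S_d$ be their product. This smooth affine variety has no non-trivial automorphisms and no non-constant units, and every morphism $\AF^1\to S_d$ is constant. Hence every automorphism of $S_d\times\AF^n$ commutes with the projection to $S_d$.

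\begin{example}[Commutativity in Theorem~\ref{thm:birational}]\label{ex:free}
Let $C=\KK[S_d]$ and $\mathfrak m=(x,y)\subset C[x,y]$. Let $p_6\in\KK[x,y]$ be a sextic form with six distinct zeros in $\mathbb P^1$, whose set has trivial stabilizer in $\mathrm{PGL}_2(\KK)$. Let $p_7$ be a form of degree $7$ outside the ideal $(\partial_xp_6,\partial_yp_6)$, whose part of degree $7$ has dimension $6<8$. Put $p=p_6+p_7$ and
$$X_d=\spec\,(C+Cp+\mathfrak m^8)\,.$$
This variety has dimension $d+2$ and carries the independent locally nilpotent derivations $x^3\partial_y$ and $y^3\partial_x$. We claim that the abstract group $\Aut(X_d)$ does not depend on $d$.

Let $G_j$ be the group of $C$-automorphisms of $C[x,y]$ that are the identity modulo $\mathfrak m^j$. Clearly $G_3\subset\Aut(X_d)$. Conversely, $g\in\Aut(X_d)$ lifts to a $C$-automorphism of the normalization $C[x,y]$. It preserves $\mathfrak m$, the radical of the conductor, so $g(p)\in Cp+\mathfrak m^8$. Its linear part is then multiplication by some $a\in C^*$. If $(q_1,q_2)$ is its quadratic part, the terms of degree $7$ give $(a^2-a)p_7+q_1\partial_xp_6+q_2\partial_yp_6=0$. Thus $a=1$, and $q_1=q_2=0$ because the two partial derivatives are coprime of degree $5$. Hence $\Aut(X_d)=G_3$.

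By the Jung--van der Kulk theorem, the automorphism group of the plane over $\Frac C$ is the amalgam of the affine and the triangular groups. So $G_2$ and $G_3$ act on the corresponding tree. Their elements are tangent to the identity at a fixed point. Therefore they meet the conjugates of the affine group trivially, edge stabilizers are trivial, and each vertex stabilizer consists in suitable coordinates of maps $(x,y+f(x))$. The condition $\exp\delta\in G_j$ means $\delta(x),\delta(y)\in\mathfrak m^j$. A non-trivial vertex stabilizer is thus a $\KK$-vector space of at most countable dimension, and so is isomorphic to $(\KK,+)$ as a group. By \cite[Chapter~I, \S5]{Se}, for $j=2,3$ the group $G_j$ is the free product of a free group $F_j$ and of one member of each conjugacy class of non-trivial vertex stabilizers.

For $\lambda\in\KK$, the elements $\exp\big(f(x+\lambda y)(\lambda\partial_x-\partial_y)\big)$ with $f\in t^jC[t]$ form a vertex stabilizer in $G_j$. These groups are pairwise non-conjugate, since conjugation by $G_2$ preserves the lowest order part of a derivation. So there are exactly $|\KK|$ conjugacy classes. Let $V_0,V_1$ be the free factors of $G_2$ corresponding to $\lambda=0,1$, and let $\overline V_i=V_i/(V_i\cap G_3)\simeq(C,+)$. The projection $G_2\to\overline V_0*\overline V_1$ kills all the vertex stabilizers of $G_3$, so the image of $G_3$ is a quotient of $F_3$. As $G_2/G_3$ is commutative, this image contains the commutator subgroup of $\overline V_0*\overline V_1$, which has cardinality $|\KK|$. We conclude that, for every $d$, the group $\Aut(X_d)$ is the free product of $|\KK|$ copies of $\ZZ$ and $|\KK|$ copies of $(\KK,+)$.
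\end{example}

\begin{example}[Birationality in Theorem~\ref{thm:birational}]\label{ex:threefolds}
Let $S=\spec C$ be an open subset of the curve $S_1$ on which some $s\in C$ has a single zero, of order one. Let $p\in\KK[x,y]$ be a general polynomial of degree $n\geq4$. The curve $\Gamma=\{p=0\}$ has a smooth projective closure without automorphisms and has $n$ points at infinity. Put
$$R_p=C[x,y,z]/(sz-p)=C[x,y,p/s]\,.$$
The threefold $X_p=\spec R_p$ is smooth and has the commuting pair $(s\partial_x,s\partial_y)$. The morphism $X_p\to S$ is intrinsic, since $S$ is not rational and the general fiber is $\AF^2$. Its special fiber is $\Gamma\times\AF^1$. So different values of $n$ give varieties that are not isomorphic, even up to a field automorphism. We claim that nevertheless
$$\Aut(X_p)=\{g\in\Aut_C(C[x,y])\mid g\equiv\id\bmod s\}\quad\text{for all such }p\,.$$

The group on the right preserves $R_p$. Conversely, $g\in\Aut(X_p)$ is the identity on $C$, and so extends to a $C_s$-automorphism of $C_s[x,y]$. Let $m\geq0$ be minimal with $h=s^mg(x)\in C[x,y]$, and suppose $m>0$. The reduction $\bar h\in\KK[x,y]$ is non-zero, and it is divisible by $p$ because $h\in sR_p$. The derivation $h_x\partial_y-h_y\partial_x$ is a $C_s$-multiple of $g\partial_yg^{-1}$, hence locally nilpotent. Its reduction is non-zero and kills $\bar h$, and therefore kills $p$. By Rentschler's theorem \cite[Chapter~4]{Fr}, $p$ is a polynomial in a coordinate, which is absurd. Hence $g(x)\in C[x,y]$, and the same holds for $y$ and for $g^{-1}$.

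Thus $g$ preserves $C[x,y]$ and its ideal $sR_p\cap C[x,y]=(s,p)$. Its reduction $\bar g\in\Aut(\AF^2)$ preserves $\Gamma$. A non-affine automorphism of the plane contracts the line at infinity and has only one point of indeterminacy, so it would map $\Gamma$ to a curve with at most two points at infinity. Therefore $\bar g$ is affine. It is the identity on $\Gamma$, so $\bar g=\id$.
\end{example}

\section{Differential operators and rings of invariants}\label{sec:operators}

The operator $\mu(\partial_x)$ in Proposition~\ref{prop:field} is not a ring homomorphism unless $\mu=1$. In this section we show that it nevertheless preserves the ring $B$, and we deduce that $\varphi$ respects rings of invariants.

We begin with a lemma on exponentials. Let $K$ be as in Section~\ref{sec:discs}. For $r>0$, let $\BB(r)$ be the ring of series $f=\sum c_nt^n\in K[[t]]$ for which $N_r(f)=\sup|c_n|r^{-n}$ is finite. The norm $N_r$ is multiplicative, being the limit of the Gauss norms $N_{r'}$ as $r'$ decreases to $r$. Since $|n!|=1$, the series $e^{at}$ is a unit of $\BB(r)$ when $|a|\leq r$.

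\begin{lemma}\label{lem:exp}
Let $F=\Frac\BB(r)\subset K((t))$ and $H=\{a\in K\mid|a|\leq r\}$. Series $e^{at}$ whose exponents $a$ are pairwise distinct modulo $H$ are linearly independent over $F$. Moreover, for any $a_1,\dots,a_n\in K$, the field $F$ is algebraically closed in $F(e^{a_1t},\dots,e^{a_nt})$.
\end{lemma}

\begin{proof}
Suppose that $\sum_jf_je^{a_jt}=0$ is a relation of minimal length with exponents distinct modulo $H$, and with $f_1=1$. Applying $d/dt-a_1$ gives a shorter relation, so $df_2/dt=(a_1-a_2)f_2$. The inequality $N_r(df/dt)\leq rN_r(f)$ holds on $\BB(r)$, and by multiplicativity on $F$. Hence $a_1-a_2\in H$, a contradiction.

For the second assertion, note that $H$ is a $\QQ$-subspace of $K$. The classes of $a_1,\dots,a_n$ therefore generate a free abelian subgroup of $K/H$. By the first assertion, the exponentials of lifts of a basis are algebraically independent over $F$. They generate the given extension, which is thus purely transcendental.
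\end{proof}

\begin{proposition}\label{prop:rigidity}
Let $L$ be a field of characteristic zero. Let $B$ and $B'$ be subrings of $L[x]$ that span $L[x]$ over $L$ and are stable under $\partial=\partial_x$. Let $\mu\in1+t^2L[[t]]$ and $c\in L^*$ satisfy
\begin{equation}\label{eq:commensurable}
c\,\mu(\partial)B\subset B'+L\qquad\text{and}\qquad c\,\mu(\partial)^{-1}B'\subset B+L\,.
\end{equation}
Let $w$ be a discrete valuation of $L(x)$ that is trivial on $\QQ$, non-trivial on $L$ and non-negative on $B$. Assume that the residue of some $b\in B$ is transcendental over the residue field of $w|_L$. Then $w(\mu(\partial)f)=w(f)$ for all $f\in L[x]$.
\end{proposition}

\begin{proof}
Embed $L(x)$, with the absolute value defined by $w$, in a complete algebraically closed valued field. Let $\xi$ be the image of $x$ and let $K$ be the closure of the algebraic closure of $L$. Write $\{|b|\leq1\}=D_0\sqcup\dots\sqcup D_q$, where $D_i$ has center $a_i\in K$ and radius $r_i$, and number the discs so that $|\xi-a_0|\leq r_0$. Choose $\rho\in K$ with $|\rho|=r_0$ and put $u=(x-a_0)/\rho$. We have $b\in K^\circ[u]$, so the residue of $u(\xi)$ is transcendental over the residue field of $K$. Consequently $|f(\xi)|=|f|_{D_0}$ for all $f\in K[x]$. We must therefore prove that $\mu(\partial)$ is an isometry for $|\cdot|_{D_0}$.

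\medskip\noindent\emph{Step 1. Two seminorms and two products.}
For $f\in K[x]$ let $\|f\|=\inf\{|\lambda|\mid f\in\lambda K^\circ B\}$, where $K^\circ B$ is the $K^\circ$-span of $B$. Define $\|f\|'$ in the same way with $B'$. These are submultiplicative ultrametric seminorms for which $\partial$ has norm at most $1$, and $|f|_{D_0}\leq\|f\|$. Put
$$\|f\|_*=\|\mu(\partial)f\|'\qquad\text{and}\qquad f*g=\mu(\partial)^{-1}\big(\mu(\partial)f\cdot\mu(\partial)g\big)\,.$$
Since $\mu(\partial)$ fixes $1$ and $x$, the commutative algebra $(K[x],*)$ has unit $1$ and is generated by $x$. The seminorm $\|\cdot\|_*$ is submultiplicative for $*$. Multiplication by $x$ in this algebra is the operator
$$T=\mu(\partial)^{-1}\circ x\circ\mu(\partial)=x-\nu(\partial),\qquad\text{where}\quad\nu=\frac1\mu\frac{d\mu}{dt}=\sum_{n\geq1}\nu_nt^n\in L[[t]]\,.$$
By \eqref{eq:commensurable}, $\|\cdot\|$ and $\|\cdot\|_*$ induce equivalent seminorms on $K[x]/K$. As $\partial$ kills $K$, it is bounded from either of the two seminorms to either one. Hence $\partial^2\nu(\partial)=\partial\circ x\circ\partial-\partial\circ T\circ\partial$ is bounded for $\|\cdot\|$.

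\medskip\noindent\emph{Step 2. The series $\nu$ belongs to $\BB(r_0)$.}
Let $E$ be the separated completion of $K[x]$ for $\|\cdot\|$, with the usual product. Since $\|b\|\leq1$ and $|\cdot|_{D_0}\leq\|\cdot\|$, the identity of $K[x]$ extends to continuous homomorphisms
$$\textstyle\prod_i\OO(D_i)\longrightarrow E\xrightarrow{\ \pi\ }\OO(D_0)\,.$$
By density their composition is the projection, so $\pi$ is surjective. Let $\epsilon_i\in E$ be the image of the unit of $\OO(D_i)$.

To a continuous linear form $\ell$ on $E$ we attach the series $\widehat\ell=\sum_n\ell(x^n)t^n/n!$. Let $M_i$ be the space of the series attached to forms vanishing on $(1-\epsilon_i)E$, and let $M_I=\sum_{i\in I}M_i$ for $I\subset\{0,\dots,q\}$. We have $e^{-a_it}\,\widehat\ell=\sum_n\ell((x-a_i)^n)t^n/n!$, and $\|\epsilon_i(x-a_i)^n\|=O(r_i^n)$. Therefore
$$M_i\subset e^{a_it}\BB(r_i)\,.$$
Composing $\pi$ with evaluation at $a_0$ shows that $e^{a_0t}\in M_0$.

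Let $h=t^2\nu$. The operator $h(\partial)$ is bounded by Step~1, and composing $\ell$ with it multiplies $\widehat\ell$ by $h$. Thus $hM_I\subset M_I$ when $I=\{0,\dots,q\}$. Choose a minimal set $I$ that contains $0$ and has this property, and suppose that $I\neq\{0\}$. Let $r=\max_{i\in I}r_i$ and let $F$ and $H$ be as in Lemma~\ref{lem:exp}. From $he^{a_0t}\in M_I$ we get $h\in F(e^{a_it}\mid i\in I)$. Multiplication by $h$ preserves the $F$-span of $M_I$, which is non-zero and finite dimensional, so $h$ is algebraic over $F$. By Lemma~\ref{lem:exp}, $h\in F$.

Let $J=\{i\in I\mid a_i-a_0\in H\}$. By the linear independence in Lemma~\ref{lem:exp} we have $M_J=M_I\cap Fe^{a_0t}$, so $hM_J\subset M_J$. But $J\neq I$. Indeed, if $j\in I$ is such that $r_j=r$, then $a_i\notin D_j=a_j+H$ for all $i\neq j$. This contradicts the minimality of $I$.

Hence $I=\{0\}$, and $he^{a_0t}\in M_0$ gives $h\in\BB(r_0)$, that is, $\nu\in\BB(r_0)$. Since $|\partial f|_{D_0}\leq|f|_{D_0}/r_0$, the operator $T$ is bounded for $|\cdot|_{D_0}$. It extends to an operator $T_0$ on $\OO(D_0)$.

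\medskip\noindent\emph{Step 3. If $T_0-a_0$ is surjective, then it is injective.}
Consider the linear form $\ell(f)=(\partial Tf)(a_0)$ on $K[x]$. It is bounded for $\|\cdot\|$ by Step~2, and for $\|\cdot\|_*$ by Step~1. Moreover $\ell(1)=1$. Each of the two seminorms is therefore equivalent to the maximum of $|\ell|$ and of the seminorm it induces on $K[x]/K$. By Step~1, $\|\cdot\|$ and $\|\cdot\|_*$ are equivalent.

It follows that the product $*$ and the operator $T$ extend continuously to $E$, and $\pi T=T_0\pi$ by density. The kernel of $\pi$ is closed and stable under $T$. Since $x$ generates a dense subalgebra of $(E,*)$, this kernel is an ideal for $*$. So the vector space $\OO(D_0)=E/\ker\pi$ carries a commutative unital algebra structure in which $T_0-a_0$ is the multiplication by an element. If this multiplication is surjective, the element is a unit.

\medskip\noindent\emph{Step 4. The bound on the coefficients.}
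Put $\gamma_n=\nu_n\rho^{-n-1}$, so that on $K[u]$ we have
$$(T-a_0)/\rho=u-\textstyle\sum_{n\geq1}\gamma_n\partial_u^n\,.$$
Suppose that $|\gamma_n|>1$ for some $n$. The numbers $|\gamma_n|$ are bounded by Step~2. The non-zero ones lie in the group generated by $|L^*|$ and $r_0$, which is discrete because a power of $r_0$ lies in $|L^*|$. Hence they have a maximum. Let $m\geq1$ be the first index where it is attained. Then $-(T_0-a_0)/(\rho\gamma_m)=U+V$, where
$$U=\sum_{n\geq m}\frac{\gamma_n}{\gamma_m}\,\partial_u^n\qquad\text{and}\qquad V=\frac1{\gamma_m}\Big(\sum_{1\leq n<m}\gamma_n\partial_u^n-u\Big)$$
are extended by continuity from $K[u]$ to $\OO(D_0)$. The operator $V$ has norm less than $1$.

For every $g\in1+tK^\circ[[t]]$, the operator $g(\partial_u)$ is a bijective isometry of $\OO(D_0)$, since both it and its inverse have norm at most $1$. The integration $u^n\mapsto u^{n+1}/(n+1)$ is also an isometry. As $U=\partial_u^m\,g(\partial_u)$ for such a $g$, it has a right inverse $\Lambda$ of norm $1$. Then $\Lambda'=\Lambda(\id+V\Lambda)^{-1}$ is a right inverse of $U+V$ of norm at most $1$. By Step~3, $U+V$ is injective, so $\Lambda'$ is also a left inverse. But $U(1)=0$, whence
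$$1=|\Lambda'(U+V)(1)|_{D_0}\leq|V(1)|_{D_0}<1\,.$$
This contradiction shows that $\gamma_n\in K^\circ$ for all $n$. Finally,
$$\mu(\partial)=\exp\Big(\sum_{n\geq1}\frac{\gamma_n}{n+1}\,\partial_u^{n+1}\Big)$$
has the form $g(\partial_u)$ with $g\in1+tK^\circ[[t]]$, and so it is an isometry.
\end{proof}

We return to the isomorphism $\theta$ and prove the main result of this section. Note that the rings of invariants are not assumed to be finitely generated.

\begin{theorem}\label{thm:invariants}
Let $(\delta_1,\delta_2)$ be a commuting pair on $X$, and let $\varphi$ and $\mu$ be as in Proposition~\ref{prop:field}. Then $\varphi$ maps $\wR^{\delta_i}$ onto $(\wR')^{\delta_i'}$ for $i=1,2$. Moreover, $\mu(\partial_x)B=B$.
\end{theorem}

\begin{proof}
Identify the function fields by $\varphi$. By symmetry it is enough to treat $i=2$, where the two rings are $B$ and $B'$. Let $c$ be the product of the elements given by Lemma~\ref{lem:B}$(i)$ for $X$ and for $Y$. Then \eqref{eq:PP} implies \eqref{eq:commensurable}. By Proposition~\ref{prop:rigidity}, the bijection $\mu(\partial_x)$ of $L[x]$ preserves each valuation in the set $W$ of Lemma~\ref{lem:B}$(ii)$. Hence $\mu(\partial_x)B=B$, and \eqref{eq:commensurable} becomes
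$$cB\subset B'+L\qquad\text{and}\qquad cB'\subset B+L\,.$$
Let $f\in B\setminus L$. Differentiating $cf^{n+1}\in B'+L$ gives $(c\,\partial_xf)f^n\in B'$ for all $n\geq0$. The Krull domain $B'$ is completely integrally closed, so $f\in B'$. Every element of $B\cap L$ is a difference of two elements of $B\setminus L$, so $B\subset B'$. The same argument gives $B'\subset B$.
\end{proof}

\section{Automorphism group of products and cylinders}\label{sec:products}

On a product of two non-rigid varieties, the two rings of invariants in Theorem~\ref{thm:invariants} generate the whole normalized coordinate ring. This leads to our main result.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be affine varieties whose automorphism groups are isomorphic as abstract groups.
\begin{enumerate}[$(i)$]
\item If $X=Z_1\times Z_2$ with $Z_1$ and $Z_2$ non-rigid, then the normalizations of $X$ and $Y$ are isomorphic up to a field automorphism.
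\item If $X=Z\times\AF^1$ with $Z$ normal and non-rigid, then $X$ and $Y$ are isomorphic up to a field automorphism.
\item If $X=Z\times\AF^2$ with $Z$ any affine variety, then $X$ and $Y$ are isomorphic up to a field automorphism.
\end{enumerate}
\end{theorem}

To descend from the normalization of $Y$ to $Y$ we need one more lemma.

\begin{lemma}\label{lem:free}
Let $\delta\in\LND(R')$ and assume that $\delta(y)=1$ for some $y\in\wR'$. If $f\delta\in A(\delta)$, then $f\in R'$.
\end{lemma}

\begin{proof}
If the $\GA$-action defined by $\delta$ fixed a point of $Y$, it would fix the finitely many points of the normalization lying over it. This is impossible since $\delta(y)=1$. Hence $\delta(R')$ generates the unit ideal of $R'$. Writing $1=\sum_jg_j\delta(h_j)$ with $g_j,h_j\in R'$, we get $f=\sum_jg_j\cdot f\delta(h_j)\in R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
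$(i)$ Let $R_i=\KK[Z_i]$ and choose non-zero derivations $\delta_i\in\LND(R_i)$. They define a commuting pair on $X$, and we identify $\KK(X)$ with $\KK(Y)$ by the isomorphism of Proposition~\ref{prop:field}. By Theorem~\ref{thm:invariants}, $\delta_i$ has the same kernel in $\wR$ and in $\wR'$. We have $\wR=\wR_1\otimes\wR_2$, where $\wR_1$ is killed by $\delta_2$ and $\wR_2$ by $\delta_1$. Hence $\wR\subset\wR'$.

Let $s_i\in R_i$ be a local slice of $\delta_i$ and let $c_i=\delta_i(s_i)$. Then $s_i$ is a local slice in both $\wR$ and $\wR'$, so the slice theorem gives $\wR'_{c_i}=\wR_{c_i}$. The common zero set of $c_1$ and $c_2$ in the normal variety $\spec\wR$ has codimension at least two. Therefore $\wR'\subset\wR_{c_1}\cap\wR_{c_2}=\wR$, and so $\wR'=\wR$.

$(ii)$ Apply the above with $Z_1=Z$, $Z_2=\spec\KK[y]$ and $\delta_2=\partial_y$. Here $P=B=\KK[Z]$ and $\wR'=R=B[y]$. If $f\in P'$, then $f\in R'$ by Lemma~\ref{lem:free}, so $P'\subset R\cap L[x]=B$. By \eqref{eq:PP} and Theorem~\ref{thm:invariants}, we have $P'+L=B+L$ and $P'\cap L=B\cap L$. It follows that $P'=B$, and thus $B\subset R'\subset B[y]$.

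Let $\mathfrak n$ be a maximal ideal of $R'$ and let $\mathfrak m=\mathfrak n\cap B$. The image of $R'$ in $R/\mathfrak mR=\KK[y]$ is a subalgebra over which $\KK[y]$ is finite, so it contains a non-constant polynomial. Being stable under $\partial_y$, it contains a polynomial of degree one, and so it equals $\KK[y]$. Hence $R=R'+\mathfrak nR$. This holds for all $\mathfrak n$, so the finite $R'$-module $R/R'$ vanishes by Nakayama's lemma.

$(iii)$ Write $R=C[x,y]$ with $C=\KK[Z]$, and apply the proof of $(i)$ to $(Z\times\AF^1)\times\AF^1$ with $\delta_1=\partial_x$ and $\delta_2=\partial_y$. Then $x,y\in\wR=\wR'$, so $P'$ and $Q'$ are contained in $R'$ by Lemma~\ref{lem:free}. We have $P=C[x]$ and $\mu(\partial_x)x=x$. By \eqref{eq:PP}, it follows that $P'\cap L=C$ and that $P'$ contains $x+a$ for some $a\in L$. Likewise, $Q'$ contains $y+b$ for some $b\in L$. The intersection of the kernels of $\partial_x$ and $\partial_y$ in $R'$ is $R'\cap L=P'\cap L=C$. Applying the slice theorem twice, we obtain $R'=C[x+a,y+b]\simeq R$.
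\end{proof}

\begin{remark}\label{rem:sharp}
One cannot avoid normalizing in $(i)$. The product of two singular normal affine toric surfaces has the same automorphism group as infinitely many non-normal varieties \cite[Theorem~A]{DLR}. Also, $(ii)$ fails for rigid $Z$, and so $\AF^2$ cannot be replaced by $\AF^1$ in $(iii)$. Indeed, for the varieties $S_d$ of Section~\ref{sec:field} we have $\Aut(S_d\times\AF^1)=\KK[S_d]\rtimes\KK^*$. For every $d\geq1$ this is the semidirect product of a vector space of countably infinite dimension with its group of homotheties.
\end{remark}

We end with two consequences of Theorem~\ref{thm:main}$(iii)$. The first says that stable isomorphism is a group theoretical notion. The second says that the non-normal toric surfaces constructed in \cite{DL}, which cannot be told apart from their normalizations by their automorphism groups, can be told apart after multiplication by $\AF^2$.

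\begin{corollary}
Let $Z$ and $Y$ be affine varieties and let $n\geq2$.
\begin{enumerate}[$(i)$]
\item The groups $\Aut(Z\times\AF^n)$ and $\Aut(Y\times\AF^n)$ are isomorphic if and only if $Z\times\AF^n$ and $Y\times\AF^n$ are isomorphic up to a field automorphism.
\item Assume that $Z$ is defined over $\QQ$, for instance that it is a not necessarily normal toric variety. If $\Aut(Y)\simeq\Aut(Z\times\AF^n)$, then $Y\simeq Z\times\AF^n$ as varieties over $\KK$.\qed
\end{enumerate}
\end{corollary}

\end{document}
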